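\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\bH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
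\newtheorem{remark}[theorem]{Remark}

\title[Shafarevich's conjecture with moving bad reduction]{Shafarevich's conjecture over function fields with moving bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shafarevich finiteness over complex function fields without fixing the places of bad reduction. On a moduli stack with a quasi-finite period map and simple monodromy, there are, up to twist, only finitely many families with full monodromy whose Hodge height is at least $\frac12+\varepsilon$ times their conductor. The constant $\frac12$ is optimal, and the finiteness is uniform in the base.

For hypersurfaces of any dimension and any degree at least three, we deduce finiteness when the number of unspecified singular fibers is at most a fixed fraction of the degree of the discriminant. Outside a proper closed subset of the moduli space, this holds with no assumption on the monodromy.
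\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$, let $K=\C(C)$, and let $T\subset C$ be a set of $r$ points. The geometric Shafarevich conjecture asks whether the non-isotrivial varieties of a given type over $K$ with good reduction outside $T$ are finite in number. Parshin and Arakelov \cite{Pa,Ar} proved this for curves, Faltings \cite{Fa} for abelian varieties under a condition on the monodromy, and Engel, Lin and Tayou \cite{ELT} for Hodge-generic hypersurfaces.

Over number fields, much more is expected. Szpiro's conjecture predicts that only finitely many elliptic curves satisfy $\log|\Delta|\ge(6+\varepsilon)\log N$, wherever their bad primes lie. Its analogue in dimension $a$ compares the Faltings height with $(\frac a2+\varepsilon)\log N$. Over $K$ the corresponding height \emph{inequalities} are classical. They do not give finiteness, because objects of bounded height come in continuous families in which the bad places move.

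\begin{question}
Does Shafarevich finiteness over $K$ persist if bad reduction is also allowed at unspecified places, provided that these are few compared with the height?
\end{question}

We answer this question affirmatively. By a \emph{family} we mean a $K$-point $f$ of a moduli stack. Two families are \emph{twists} of each other if they become isomorphic over $\overline K$, that is, if they define the same map to the coarse space.

Let $\cU_{n,d}$ be the stack of smooth hypersurfaces of degree $d$ in $\bP^{n+1}$, with coarse space $U_{n,d}$. The discriminant is a section of an ample $\Q$-line bundle on the GIT compactification $\overline U_{n,d}$. Let $\disc(f)$ be the degree of its pullback to $C$. This is the degree of the discriminant of any model with GIT-semistable fibers, and it is positive exactly when $f$ is non-isotrivial. Let $b_T(f)$ be the number of places of bad reduction outside $T$.

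\begin{theorem}\label{thm:hyp}
Let $n\ge1$ and $d\ge3$. There are a constant $\delta>0$ and a closed subset $Z\subsetneq U_{n,d}$, depending only on $(n,d)$, with the following property. Up to twist, there are only finitely many non-isotrivial families $f\in\cU_{n,d}(K)$ which are Hodge-generic or not contained in $Z$, and which satisfy
\[
b_T(f)\le\delta\cdot\disc(f).
\]
Their number is bounded in terms of $n,d,g,r$.
\end{theorem}

The Hodge-generic case with $b_T(f)=0$ is \cite[Theorems 1.4 and 1.5]{ELT}. Theorem \ref{thm:hyp} also gives at once the finiteness of Campana points.

\begin{corollary}
The same finiteness holds if the inequality is replaced by the condition that the pulled-back discriminant vanishes to order at least $1/\delta$ at every bad place outside $T$.
\end{corollary}

For abelian varieties we determine the exact threshold. Write $h_F(A)$ for the stable Faltings height and $c_T(A)$ for the degree of the conductor outside $T$.

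\begin{theorem}\label{thm:ab}
Let $a\ge1$ and $\varepsilon>0$. Up to twist, there are only finitely many principally polarized abelian varieties $A/K$ of dimension $a$ with Zariski dense monodromy in $\mathrm{Sp}_{2a}$ and
\[
h_F(A)\ge\Big(\frac a2+\varepsilon\Big)\,c_T(A).
\]
For every $a$, the statement is false with $\varepsilon=0$.
\end{theorem}

Counting up to twist is unavoidable: a quadratic twist ramified at two moving points preserves $h_F$ and adds at most $4a$ to the conductor.

\subsection{Main contribution and earlier work}
Let $\V$ be a polarized $\Z$-variation of Hodge structure ($\Z$-PVHS) on a stack $\cM$, and let $f\in\cM(K)$. We define the \emph{height} and the \emph{conductor} of $f$ by
\[
h(f,\V)=\max_{q:\,\cF^q\ne0}\frac{\deg f^*\cF^q}{\rk \cF^q},
\qquad
c_T(f,\V)=\sum_{p\in C\setminus T}\rk(\tau_p-1).
\]
Here $\cF^\bullet$ is the Hodge filtration, degrees are stable degrees (see \S\ref{ss:background}), and $\tau_p$ is the local monodromy of $f^*\V$ at $p$.

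\begin{theorem}\label{thm:main}
Let $\cM$ be a smooth connected separated Deligne--Mumford stack of finite type over $\C$. Let $\V_1,\dots,\V_m$ be $\Z$-PVHS on $\cM$ whose algebraic monodromy groups $\bH_i$ are $\Q$-simple and whose joint period map is quasi-finite. Let $\varepsilon>0$.

Then, up to twist, there are only finitely many $f\in\cM(K)$ such that, for every $i$, the variation $f^*\V_i$ has algebraic monodromy group $\bH_i$ and
\begin{equation}\label{eq:szpiro}
h(f,\V_i)\ge\Big(\frac12+\varepsilon\Big)\,c_T(f,\V_i).
\end{equation}
Their number is bounded in terms of $(\cM,\V_1,\dots,\V_m)$, $\varepsilon$, $g$ and $r$. The statement is false in general for $\varepsilon=0$.
\end{theorem}

Theorems \ref{thm:hyp} and \ref{thm:main} extend to bases of any dimension. Condition \eqref{eq:szpiro} is automatic for families with good reduction outside $T$, and this case recovers the main theorem \cite[Theorem 1.9]{ELT}, including non-simple monodromy groups. Both points are explained in \S\ref{ss:higher}.

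The closest earlier results are \cite{ELT} and the work of Chen, Hu, Sun and Zuo \cite{CHSZ}. The latter obtain finiteness outside a proper closed subset when the derived Mumford--Tate group is $\Q$-simple and the period domain is not Hermitian of rank at least two. Both papers fix the bad locus. A deformation of a family is then defined over a product and yields a flat endomorphism, as in \cite{Fa,Pe}. When the bad places move there is no such endomorphism, and families with full monodromy do deform. Our replacement is Theorem \ref{thm:rigid}: \emph{a family that deforms satisfies an Arakelov inequality in which neither the genus nor the fixed bad places appear.}

The idea of bounding Harder--Narasimhan slopes by means of an irreducible connection is well known; see \cite{EV}, and \cite{LL} for isomonodromic deformations. Comparing consecutive slopes in the usual way loses a factor of the rank. The optimal constant comes instead from the local zero estimate of Lemma \ref{lem:local}.

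In \S\ref{sec:hyp} we use the cyclic cover to realize the whole Jacobian ring as a Higgs bundle, an idea of Viehweg and Zuo \cite{VZ,Z2}. We also use the curvature methods of \cite{Z1,Br,BC}. We do not determine the best $\delta$ or the smallest $Z$ in Theorem \ref{thm:hyp}. Some $Z$ is needed in general, because of sums $F_1(x)+F_2(y)$ in separate variables; compare \cite{VZ}.

\subsection{Strategy of the proof}
Take the maximal destabilizing subbundles of an irreducible flat bundle and of its dual, and differentiate the first until it pairs nontrivially with the second. However many derivatives this takes, the resulting pairing has a pole of order at most $\rk(\tau_p-1)$ at each singular point $p$. Differentiating along $C$ gives boundedness. Differentiating along the parameter of a deformation creates poles only at the moving points, and gives rigidity.

\subsection{Organization of the paper}
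Section \ref{sec:bounded} contains the zero estimate and the boundedness statement. Section \ref{sec:rigid} treats rigidity and proves Theorems \ref{thm:main} and \ref{thm:ab}. Section \ref{sec:hyp} proves Theorem \ref{thm:hyp}.

\section{Boundedness results}\label{sec:bounded}

\subsection{Hodge-theoretic background}\label{ss:background}
The algebraic monodromy group of a $\Z$-PVHS is the identity component of the Zariski closure of its monodromy. We use the following standard facts on algebraic bases \cite{Sc,De,An}. The underlying local system is semisimple and self-dual, and has quasi-unipotent local monodromy. When the local monodromy is unipotent, the $\cF^q$ extend to subbundles of the Deligne extension. The monodromy is finite if and only if the period map is constant. The algebraic monodromy group is normal in the derived group of the generic Mumford--Tate group. A family is \emph{Hodge-generic} if it has the same generic Mumford--Tate group as the ambient stack; for hypersurfaces this refers to the primitive cohomology.

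Consider a complex local system on a punctured disc, with fiber $W$ and quasi-unipotent monodromy $\tau$. Write $W=\bigoplus_{\alpha\in\Q/\Z}W_\alpha$, with $\tau^{-1}=e^{2\pi i(\alpha+N)}$ on $W_\alpha$ and $N$ nilpotent. In a flat frame, meromorphic sections of the associated regular connection and of its dual have expansions
\begin{equation}\label{eq:expansion}
u(z)=\sum_{\alpha\in\Q}z^{\alpha}z^{N}u_\alpha,\qquad
v(z)=\sum_{\beta\in\Q}z^{\beta}z^{-N^t}v_\beta,
\end{equation}
with $u_\alpha\in W_\alpha$ and $v_\beta\in(W_{-\beta})^*$. We put $\ord u=\min\{\alpha:u_\alpha\ne0\}$, and likewise for $v$.

Now let $\W$ be such a local system on a dense open subset of $C$. The functions $\ord_p$ make its regular connection into a parabolic bundle. A subbundle $L$, with a basis of rational sections $u_1,\dots,u_k$, has
\[
\deg L=\sum_{p\in C}\ord_p(u_1\wedge\dots\wedge u_k),\qquad \mu(L)=\deg L/k.
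\]
Equivalently, one computes the degree inside the Deligne extension on a cover where the local monodromy is unipotent, and divides by the degree of the cover. The whole bundle has degree $0$, so the largest slope $\mu_{\max}(\W)$ of a subbundle is nonnegative. It is attained by a semistable subbundle.

A nonzero map of semistable parabolic bundles cannot decrease the slope. We use this in the following form. Let $L,L'$ be semistable, let $A$ be a line bundle, and let $\Psi$ be a nonzero rational bilinear map $L\times L'\to A$. Suppose that $\ord_p\Psi(u,v)\ge\ord_pu+\ord_pv-c_p$ for all $p,u,v$. Then
\begin{equation}\label{eq:slope}
\mu(L)+\mu(L')\le\deg A+\sum_pc_p .
\end{equation}
The same holds for parabolic bundles on a curve over any field of characteristic zero, with closed points weighted by their degrees.

For a $\Z$-PVHS $\V$ on an open subset of $C$, define $h(\V)$ as in the introduction. Then $0\le h(\V)\le\mu_{\max}(\V)$. If the monodromy is infinite, the Griffiths bundle $\bigotimes_q\det\cF^q$ has positive degree, so $h(\V)>0$.

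\subsection{An Arakelov inequality with the conductor}

\begin{lemma}\label{lem:local}
Let $u,v$ be as in \eqref{eq:expansion}, with $\ord u>-1$ and $\ord v>-1$, and put $c=\rk(\tau-1)$. Suppose that $\langle d^iu/dz^i,v\rangle$ vanishes identically for $0\le i<j$. Then $\langle d^ju/dz^j,v\rangle$ has a pole of order at most $c$ at $z=0$.
\end{lemma}

\begin{proof}
Put $P_{\alpha\beta}(w)=\langle e^{wN}u_\alpha,v_\beta\rangle$. This polynomial is zero unless $\alpha,\beta>-1$ and $\alpha+\beta\in\Z$. For small $w$ we have
\[
\langle u(ze^w),v(z)\rangle=\sum_{m\ge-1}z^m\psi_m(w),\qquad
\psi_m(w)=\sum_{\alpha+\beta=m}e^{\alpha w}P_{\alpha\beta}(w),
\]
where the second sum is finite. By hypothesis, the left side is $\frac{w^j}{j!}z^j\langle d^ju/dz^j,v\rangle+O(w^{j+1})$. Hence every $\psi_m$ vanishes to order at least $j$ at $w=0$, and
\[
\langle d^ju/dz^j,v\rangle=\sum_m\psi_m^{(j)}(0)\,z^{m-j}.
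\]
It suffices to show that $\psi_m\ne0$ implies $j\le m+c$.

Put $u'_\alpha=u_\alpha$ if $\alpha\notin\Z$, and $u'_\alpha=Nu_\alpha$ if $\alpha\in\Z$. All the vectors $N^iu'_\alpha$ lie in $\im(\tau-1)$. Let $k_{\alpha,\beta}$ be the least $k\ge0$ such that $\langle N^iu'_\alpha,v_\beta\rangle=0$ for all $i\ge k$. Then $\deg P_{\alpha\beta}<k_{\alpha,\beta}$ if $\alpha\notin\Z$, and $\deg P_{\alpha\beta}\le k_{\alpha,\beta}$ if $\alpha\in\Z$. Let $m_0$ be the least value of $\alpha+\beta$ for which $k_{\alpha,\beta}>0$, with $m_0=\infty$ if there is none.

If $m<m_0$, then $\psi_m$ is a polynomial in $e^w$ of degree at most $m$. If it is nonzero, then $j\le m$. It remains to prove that $j\le m_0+c$ when $m_0$ is finite.

Write $k_\alpha=k_{\alpha,m_0-\alpha}$. Pair the vectors $N^iu'_\alpha$, for $0\le i<k_\alpha$, with the functionals $(N^t)^lv_{m_0-\alpha'}$, for $0\le l<k_{\alpha'}$. The block $(\alpha,\alpha')$ of the resulting square matrix is zero for $\alpha<\alpha'$, by minimality of $m_0$. In a diagonal block, the entry $(i,l)$ is zero for $i+l\ge k_\alpha$ and nonzero for $i+l=k_\alpha-1$. So the matrix is invertible and the vectors are linearly independent. This gives $\sum_\alpha k_\alpha\le c$.

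The function $\psi_{m_0}$ is nonzero, and it is annihilated by
\[
\prod_{i=0}^{m_0}\Big(\frac d{dw}-i\Big)\prod_\alpha\Big(\frac d{dw}-\alpha\Big)^{k_\alpha},
\]
an operator of order at most $m_0+1+c$. It therefore vanishes to order at most $m_0+c$ at $w=0$, so $j\le m_0+c$.
\end{proof}

\begin{lemma}\label{lem:selfdual}
Let $\V$ be a semisimple self-dual local system. Let $\phi$ be a nonnegative function on its direct summands which is additive and invariant under isomorphism and duality. If $\mu_{\max}(\W)+\mu_{\max}(\W^\vee)\le\phi(\W)$ for every irreducible summand $\W$, then $2\mu_{\max}(\V)\le\phi(\V)$.
\end{lemma}

\begin{proof}
Choose $\W$ irreducible with $\mu_{\max}(\W)=\mu_{\max}(\V)$. If $\W\cong\W^\vee$, the claim is clear. Otherwise $\W\oplus\W^\vee$ is a summand of $\V$. Since $\mu_{\max}(\W^\vee)\ge0$, we get $2\mu_{\max}(\W)\le2\phi(\W)\le\phi(\V)$.
\end{proof}

\begin{proposition}\label{prop:arakelov}
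Every $\Z$-PVHS $\V$ on a dense open subset of $C$ satisfies
\[
2h(\V)\le 2g\rk\V+\sum_{p\in C}\rk(\tau_p-1).
\]
\end{proposition}

\begin{proof}
Let $\W$ be an irreducible summand of $\V_\C$, and put $c_p=\rk(\tau_p-1\mid\W)$. Let $L$ and $L'$ be semistable subbundles of maximal slope for $\W$ and $\W^\vee$. Choose a nonconstant $z\in K$. By irreducibility, the derivatives of order less than $\rk\W$ of the sections of $L$ span the generic fiber. So there is a least $j$, with $j<\rk\W$, for which
\[
\Psi(u,v)=\langle\nabla_{d/dz}^ju,v\rangle\,(dz)^{j}
\]
is not identically zero on $L\times L'$. By minimality, $\Psi$ is $K$-bilinear and independent of $z$.

At a point $p$, multiply $u$ and $v$ by powers of a uniformizer so that their orders lie in $(-1,0]$. Lemma \ref{lem:local} gives $\ord_p\Psi(u,v)\ge-c_p\ge\ord_pu+\ord_pv-c_p$. By \eqref{eq:slope},
\[
\mu(L)+\mu(L')\le j(2g-2)+\sum_pc_p\le 2g\rk\W+\sum_pc_p .
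\]
Now apply Lemma \ref{lem:selfdual}.
\end{proof}

\subsection{Boundedness of families}\label{ss:bounded}
Let $\cM$ be a stack as in Theorem \ref{thm:main}, with coarse space $M$. Let $\V$ be a direct sum of $\Z$-PVHS with quasi-finite period map. No assumption on the monodromy is made in this subsection.

Let $\cM'\to\cM$ be the connected Galois cover trivializing $\V/3\V$, let $\Gamma$ be its group, and let $Y$ be the coarse space of $\cM'$. By Minkowski's lemma the stabilizers of $\cM'$ act trivially on $\V$, and the local monodromy on $\cM'$ is unipotent. Thus $\V$ descends to $[Y/\Gamma]$, whose coarse space is again $M$. Since we count up to twist, we may replace a family by its image in $[Y/\Gamma](K)$.

As in \cite{ELT}, we use the theorem of Bakker, Brunebarbe and Tsimerman \cite[Theorem 1.1 and its refinement in \S6]{BBT}. It says that $Y$ is embedded in a projective space by sections of a power of the Griffiths bundle which extend to the Deligne extension on a log resolution. (Summands of different weights are brought to the same weight by tensoring with constant Hodge structures.) We take the embedding to be $\Gamma$-equivariant and write $\overline Y$ for the closure.

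A family $f$ determines a branched $\Gamma$-cover $C'\to C$, possibly disconnected, and an equivariant map $f':C'\to\overline Y$. The above sections pull back to regular sections on $C'$. Hence
\begin{equation}\label{eq:degree}
\deg f'^*\mathcal O(1)\le A_0\max_i h(f,\V_i),
\end{equation}
where the $\V_i$ are the given summands and $A_0$ depends only on $(\cM,\V)$. Let $D_f\subset C$ be the union of $T$, the branch locus of $C'\to C$, and the image of $f'^{-1}(\overline Y\setminus Y)$.

Fix a scheme $Q$ of finite type carrying a family of $r$-pointed curves of genus $g$ in which every $(C,T)$ occurs.

\begin{proposition}\label{prop:bounded}
Let $\ell\ge0$. There are finitely many smooth connected varieties $P\to Q$, each carrying an algebraic family of data $(C,T,C',f')$, such that:
\begin{enumerate}
\item every $f$ for which $f^*\V$ has nontrivial local monodromy at no more than $\ell$ points occurs in one of them, over any given point of $Q$ representing $(C,T)$;
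\item the sets $D_f$ form a divisor which is finite \'etale over $P$;
\item the algebraic monodromy group, the height and the conductor $c_T$ of each $f^*\V_i$ are constant on $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $f$ as in (1), the cover $C'\to C$ has at most $\ell$ branch points. Such covers form a family of finite type over $Q$. The degree of $f'$ is bounded by Proposition \ref{prop:arakelov} and \eqref{eq:degree}. Equivariant maps of bounded degree which send the generic points into $Y$ form a scheme of finite type over the family of covers. Stratify this scheme so that the strata are smooth and (2) holds.

On a stratum, the curves $C\setminus D_f$ form a topologically locally trivial family with a local system on its total space. So the monodromy groups and conductors are constant. On the total space of the curves $C'$, the Hodge bundles extend across the boundary, compatibly with restriction to the fibers. So their degrees are constant.
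\end{proof}

A map from a smooth connected curve $B$ to a fiber of $P\to Q$ gives a divisor $D\subset C\times B$, finite \'etale over $B$ and containing $T\times B$, and a morphism
\[
X=(C\times B)\setminus D\longrightarrow[Y/\Gamma].
\]
We call this a \emph{deformation in $P$}. It is \emph{trivial} if the induced rational map from $C\times\{t\}$ to $M$ is independent of $t\in B$.

\begin{corollary}\label{cor:count}
If every deformation in $P$ is trivial, then the number of families over a given point of $Q$ occurring in $P$, counted up to twist, is bounded independently of that point.
\end{corollary}

\begin{proof}
Any two points of an irreducible variety lie on an irreducible curve. So each irreducible component of a fiber of $P\to Q$ contributes one family up to twist. The number of such components is bounded.
\end{proof}

\section{Rigidity results}\label{sec:rigid}

\subsection{Rigidity of period maps}
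Let $B$ be a smooth connected curve, let $D\subset C\times B$ be finite \'etale over $B$, and let $X$ be the complement of $D$. Call a component of $D$ \emph{fixed} if it has the form $\{p\}\times B$, and \emph{moving} otherwise. For $s\in C$, put $X_s=X\cap(\{s\}\times B)$. For a local system $\W$ on $X$, put
\[
c_{\rm mov}(\W)=\sum_{x\text{ moving}}\deg(x/B)\cdot\rk(\tau_x-1).
\]

\begin{theorem}\label{thm:rigid}
Let $\V$ be a $\Z$-PVHS on $X$ with $\Q$-simple algebraic monodromy group. Suppose that its period map is nonconstant on $X_s$ for general $s$. Then its restriction $\V_t$ to the fiber over any $t\in B$ satisfies
\[
h(\V_t)\le\tfrac12\,c_{\rm mov}(\V).
\]
\end{theorem}

\begin{proof}
The height is independent of $t$, so we may shrink $B$.

\emph{Step 1: irreducibility along $X_s$.}
Over a dense open set $C^\circ\subset C$, the map $X\to C$ is a topological fibration with connected fibers. This gives an exact sequence
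\[
\pi_1(X_s)\to\pi_1(X|_{C^\circ})\to\pi_1(C^\circ)\to1,
\]
and the middle group surjects onto $\pi_1(X)$. Let $\mathbf G_s\subset\mathbf G$ be the Zariski closures over $\Q$ of the monodromy groups of $X_s$ and $X$. Then $\mathbf G_s$ is normal in $\mathbf G$, and it is infinite by hypothesis. Since $\mathbf G^\circ$ is $\Q$-simple, $\mathbf G/\mathbf G_s$ is finite.

This finite group is a quotient of $\pi_1(C^\circ)$. Replace $C$ by the corresponding cover. Both $h$ and $c_{\rm mov}$ are multiplied by its degree, because the cover is generically unramified along the moving components. We may therefore assume that $\mathbf G_s=\mathbf G$. Every irreducible summand $\W$ of $\V_\C$ then remains irreducible on the general $X_s$.

\emph{Step 2: the pairing.}
Let $k=\C(B)$. The closed points $x$ of the curve $C_k$ are the irreducible curves in $C\times B$ which dominate $B$. The orders along these curves make the regular connection of $\W$ into a parabolic bundle of degree zero on $C_k$. Let $L$ and $L'$ be semistable subbundles of maximal slope for $\W$ and $\W^\vee$.

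Let $\partial$ be a nonzero rational vector field on $B$, regarded as a vector field on $C\times B$. The sections $\nabla_\partial^iu$, with $u\in L$ and $i\ge0$, span a $\nabla_\partial$-stable subspace of the generic fiber. This subspace restricts to a nonzero flat subbundle on a dense open subset of the general $X_s$. By Step 1 it is the whole generic fiber. So there is a least $j$ for which
\[
\Psi(u,v)=\langle\nabla_\partial^ju,v\rangle
\]
is not identically zero on $L\times L'$. By minimality, $\Psi$ is bilinear over $k(C)$.

\emph{Step 3: the poles.}
Along $x=\{p\}\times B$, the operator $\nabla_\partial$ only differentiates the coefficients $u_\alpha$ in \eqref{eq:expansion} with respect to $t$. Hence
\[
\ord_x\Psi(u,v)\ge\ord_xu+\ord_xv .
\]
The same inequality holds if $x\not\subset D$, as one sees by rescaling $u$ and $v$ to have order zero.

Let $x$ be a moving component. Near a general point of $x$ there are analytic coordinates $(s,z)$ with $\partial=\partial/\partial z$ and $x=\{z=0\}$. Rescale $u$ and $v$ so that their orders lie in $(-1,0]$, and apply Lemma \ref{lem:local} for each general fixed value of $s$. We obtain
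\[
\ord_x\Psi(u,v)\ge\ord_xu+\ord_xv-\rk(\tau_x-1\mid\W).
\]

By \eqref{eq:slope} with $A=\mathcal O$, we have $\mu_{\max}(\W)+\mu_{\max}(\W^\vee)\le c_{\rm mov}(\W)$ on $C_k$. Lemma \ref{lem:selfdual} gives $2\mu_{\max}(\V)\le c_{\rm mov}(\V)$. The theorem follows, since the Hodge bundles have the same degrees on $C_k$ as on $C\times\{t\}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:ab}}

\begin{proof}[Proof of finiteness]
Let $f$ be as in Theorem \ref{thm:main}. Proposition \ref{prop:arakelov} and \eqref{eq:szpiro} give
\[
2\varepsilon\,c_T(f,\V_i)\le(2g+r)\rk\V_i .
\]
This bounds the number of points with nontrivial local monodromy, so Proposition \ref{prop:bounded} applies to $\V=\bigoplus\V_i$. Keep only those $P$ which contain such an $f$. Every member of such a $P$ has algebraic monodromy groups $\bH_i$ and satisfies \eqref{eq:szpiro}. Its heights are positive, so
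\begin{equation}\label{eq:strict}
h(f,\V_i)>\tfrac12\,c_T(f,\V_i)\qquad\text{for all }i.
\end{equation}

Suppose that there is a nontrivial deformation $X$ in $P$. Then $X_s\to M$ is nonconstant for general $s$. By quasi-finiteness, so is the period map of some $\V_i$. The algebraic monodromy group of $\V_i$ on $X$ contains that of a member and is contained in $\bH_i$, so it equals $\bH_i$. The moving components of $D$ are disjoint from $T\times B$, so $c_{\rm mov}(\V_i)\le c_T(f,\V_i)$. Theorem \ref{thm:rigid} now contradicts \eqref{eq:strict}. Corollary \ref{cor:count} gives finiteness and uniformity.

For Theorem \ref{thm:ab}, take $\cM=\mathcal A_a$ with its variation of weight one. Then $h=h_F/a$, and $\rk(\tau_p-1)$ is the exponent of the conductor at $p$.
\end{proof}

\begin{proof}[Proof of sharpness]
Let $p_0,p_1$ be general polynomials of degree $2a+1$. For general $t\in\C$, consider the family of curves of genus $a$ over the $s$-line $C=\bP^1$ given by
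\[
y^2=(x-t)\big(p_0(x)-s^2p_1(x)\big).
\]
Its total space is a double cover of $\bP^1\times\bP^1$ branched in bidegree $(2a+2,2)$. Every fiber is irreducible with at most one node. The relative dualizing sheaf is the pullback of $\mathcal O(a-1,1)$, so the Hodge bundle is $\mathcal O(1)^{\oplus a}$. Thus the Jacobian $A_t$ has $h_F(A_t)=a$.

Let $T$ be the set of $s$ for which the binary form $p_0-s^2p_1$ has a multiple root. It does not depend on $t$. The only bad places outside $T$ are the two solutions of $s^2=p_0(t)/p_1(t)$, and the local monodromy at each is a transvection. Hence $c_T(A_t)=2$ and $h_F(A_t)=\frac a2c_T(A_t)$. These two places map to the boundary of $\mathcal A_a$ and move with $t$. So the $A_t$ give infinitely many families up to twist.

Finally, by the Lefschetz theorem, the general pencil spanned by $p_0,p_1$ has the same monodromy as the family of all hyperelliptic curves branched at $t$. This monodromy is Zariski dense in $\mathrm{Sp}_{2a}$ \cite{AC}, and it remains so after the base change $s\mapsto s^2$.
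\end{proof}

\subsection{Higher-dimensional bases and fixed bad locus}\label{ss:higher}
Let $\overline S$ be a smooth variety, closed in a projective space, of sectional genus $g$. Let $T\subsetneq\overline S$ be a closed subset whose divisorial part has degree $r$. For a family over $\C(\overline S)$, define $h$, $c_T$, $b_T$ and $\disc$ by restriction to a very general linear curve section.

\begin{corollary}\label{cor:higher}
The finiteness statements of Theorems \ref{thm:hyp} and \ref{thm:main} hold over $\C(\overline S)$, with the same bounds in terms of $g$ and $r$.
\end{corollary}

\begin{proof}
Take finitely many families, no two of which are twists. Their restrictions to a very general curve section still define distinct maps to the coarse space. They have the same monodromy groups as before, by the Lefschetz theorem. Being non-isotrivial, Hodge-generic, or not contained in $Z$ is also preserved. So the bound for curves applies.
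\end{proof}

\begin{remark}
We explain how to recover \cite[Theorem 1.9]{ELT}. There, $\cM$ has an immersive period map with an arbitrary algebraic monodromy group $\bH$, and one counts maps $S\to\cM$ with algebraic monodromy $\bH$.

On a finite \'etale cover of $\cM$, the $\Q$-simple ideals of $\mathrm{Lie}\,\bH$ are subvariations $\V_i\subset\End\V$ with $\Q$-simple monodromy. Their joint period map is immersive, because the Higgs field takes values in $\mathrm{Lie}\,\bH$. Each map from $S$ lifts to this cover over one of finitely many finite \'etale covers of $S$. Corollary \ref{cor:higher}, with $c_T=0$, gives finiteness up to twist.

The scheme of isomorphisms between two maps $S\to\cM$ is finite and unramified over $S$, so its dominant components are \'etale. The twists of a given map which are defined over all of $S$ therefore inject into $H^1(\pi_1(S),G)$, where $G$ is the geometric generic automorphism group. This is a finite set. All these bounds are uniform when $S$ varies in an algebraic family, since the compactifications and covers can be formed in families after stratifying the parameter space.
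\end{remark}

\section{Families of hypersurfaces}\label{sec:hyp}

\subsection{The Jacobian ring}
Let $F$ be a smooth form of degree $d$ in $n+2$ variables, with Jacobian ideal $J$ and Jacobian ring $R=\bigoplus R_k$. This is an Artinian complete intersection with socle $R_\sigma$, where $\sigma=(n+2)(d-2)$. Its Hilbert function is symmetric and unimodal, and $R_d$ is the tangent space of $\cU_{n,d}$.

Let $\V$ be the primitive cohomology of $\{F=0\}$, and let $\V'$ be that of the cyclic cover $\{z^d=F\}$. By Griffiths' theory (see \cite[Chapter 6]{Vo} and \cite{VZ}), the Hodge pieces of $\V$ are the $R_k$ with $d\mid k+n+2$. The Hodge pieces of the $\mu_d$-eigenspaces of $\V'$ are the other $R_k$. After rescaling these identifications, the Higgs field in the direction $\xi\in R_d$ is multiplication by $\xi$. We give $R$ the Hodge metric and write $\xi^*$ for the adjoint operator. Except for cubic surfaces, $\V$ has an immersive period map, and its algebraic monodromy group is the full special orthogonal or symplectic group \cite{Be}.

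The variation $\V'$ is defined only on a $\mu_d$-gerbe over $\cU_{n,d}$, but
\[
\E=\End(\V)\oplus\End_{\mu_d}(\V')
\]
descends to $\cU_{n,d}$. Multiplication embeds the tangent bundle into $\gr^{-1}\E$, since $\xi\cdot1=\xi$. The Higgs field of $\E$ is $\ad\xi$, so its period map is immersive. We apply \S\ref{ss:bounded} to $\E$. The automorphisms of a hypersurface act faithfully on $\End(R_1)\subset\gr^0\E$. Therefore $\cU_{n,d}=[Y/\Gamma]$, and $Y$ is smooth.

\begin{lemma}\label{lem:pairs}
Suppose that there are nonzero $\xi,\eta\in R_d$ with $[\eta^*,\xi]=0$ on $R$. Then $\sigma\ge2d$. If $(n,d)=(2,4)$ or $(4,3)$, then $F$ lies in a fixed proper closed subset of the space of forms.
\end{lemma}

\begin{proof}
The operator $\eta$ commutes with $\xi$ and $\xi^*$. So it commutes with the orthogonal projections onto $\im\xi^a$ and $\ker\xi$. This gives
\[
\im\xi^a\cap\im\eta^b=\im(\xi^a\eta^b),\qquad\ker(\xi\eta)=\ker\xi+\ker\eta .
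\]
Every nonzero ideal of $R$ contains the socle. Hence $\xi^a\eta^b\ne0$ whenever $\xi^a\neq0$ and $\eta^b\neq0$. In particular $\xi\eta\ne0$, so $\sigma\ge2d$.

In the two special cases we have $\sigma=2d$ and $n+2=2e$, with $e=2$ or $3$. Then $\xi^2=\eta^2=0$, and $\xi\eta$ kills $R_1$. Exchanging $\xi$ and $\eta$ if necessary, we may assume that $\xi$ kills independent linear forms $y_1,\dots,y_e$. Let $\Lambda=\{y=0\}\subset\C^{2e}$. By duality, $(R/(y))_d\ne0$. But $R/(y)$ is a quotient of a complete intersection of $e$ forms of degree $d-1$, whose socle has degree $e(d-2)=d$. So it equals that complete intersection, and
\[
\Lambda'=\{v\in\C^{2e}:\partial_vF|_\Lambda=0\}
\]
has dimension $e$.

Pairs $(\Lambda,\Lambda')$ with $\dim(\Lambda\cap\Lambda')=i$ depend on $2e^2-i^2$ parameters. Each imposes $\dim(\Lambda'\cdot\mathrm{Sym}^{d-1}\Lambda)$ linear conditions on $F$. For $i=0,\dots,e$ these numbers are
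\[
\begin{array}{c|c|c}
(n,d)&\text{parameters}&\text{conditions}\\\hline
(2,4)&8,\ 7,\ 4&8,\ 8,\ 5\\
(4,3)&18,\ 17,\ 14,\ 9&18,\ 18,\ 15,\ 10
\end{array}
\]
So only $i=0$ can occur for general $F$. The triples $(F,\Lambda,\Lambda')$ with $i=0$ form an irreducible variety of the same dimension as the space of forms. It remains to show that $\xi^2=0$ fails at its general point.

Choose coordinates $(x,y)$ with $\Lambda'=\{x=0\}$. Then
\[
F=F_0(x)+\tfrac12\sum m_{ij}(x)y_iy_j+O(y^3),\qquad
\partial_{y_i}F=\sum_j\widetilde m_{ij}y_j,
\]
with $m$ symmetric and $\widetilde m|_{y=0}=m$. Linkage for the complete intersections $J\subset(\partial_xF,y)$ shows that the ideals $(y)$ and $(\det\widetilde m)$ of $R$ are annihilators of each other. Since $\det\widetilde m$ has degree $d$, it is proportional to $\xi$. Thus $\xi^2=0$ if and only if $\det m$ lies in the Jacobian ideal of $F_0$. This fails for $F_0=\sum x_i^d$ and $m=\mathrm{diag}(x_i^{d-2})$, and hence for general $(F_0,m)$.
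\end{proof}

\subsection{Negativity of tangent lines}
Let $\Pi^\circ\to Y$ be the bundle of lines in the tangent bundle. Choose a smooth projective compactification $\Pi$ with normal crossing boundary. After blowing up in the boundary, $\Pi$ maps to $\overline U_{n,d}$, and the tautological line extends to a line subbundle $\cL^{-1}$ of the Deligne extension of $\gr^{-1}\E$.

\begin{proposition}\label{prop:negative}
There are $\kappa>0$ and a closed subset $Z\subsetneq U_{n,d}$ with the following property. Let $C'$ be a smooth projective curve, and let $\nu:C'\to\Pi$ send the generic point to a point of $\Pi^\circ$ not lying over $Z$. Then $\deg\nu^*\cL\ge\kappa\disc(\nu)$. If $\sigma<2d$, one can take $Z=\varnothing$.
\end{proposition}

\begin{proof}
\emph{Step 1: the augmented base locus.}
Since $R$ is commutative, $\cL^{-1}$ lies in the kernel of the Higgs field. Hence $\cL$ is nef, and its Hodge metric extends to a semipositive singular metric \cite{Z1}, \cite[Theorems 1.2 and 1.4]{Br}. Let $\xi$ be a local generator of $\cL^{-1}$ on $\Pi^\circ$, and let $v$ be a tangent vector with image $\eta\in R_d$. Up to a positive constant, the curvature form of $\cL$ is
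\begin{equation}\label{eq:curv}
\omega(v,\bar v)=\frac{\|[\eta^*,\xi]\|^2+\|(\nabla^{\rm Ch}_v\xi)^\perp\|^2}{\|\xi\|^2},
\end{equation}
where $\nabla^{\rm Ch}$ is the Chern connection and $\perp$ denotes the component orthogonal to $\xi$.

Let $\mathbf B_+$ be the stable base locus of $\cL-A$, for a sufficiently small ample $\Q$-divisor $A$. Let $Z$ be the image of $\mathbf B_+\cap\Pi^\circ$ in $U_{n,d}$, which is closed. On a curve not contained in $\mathbf B_+$ we have $\deg\cL\ge\deg A$, and this gives the required inequality. We must show that $Z\ne U_{n,d}$.

By Nakamaye's theorem \cite[Theorem 10.3.5 and Lemma 10.3.6]{La}, every irreducible component $\Sigma$ of $\mathbf B_+$ has positive dimension, and $\cL|_\Sigma$ is not big. A line bundle with a semipositive singular metric which is smooth and strictly positive on an open set is big \cite{Bo}. So $\omega|_\Sigma$ has a nonzero null vector at every smooth point of $\Sigma\cap\Pi^\circ$. The image $\eta$ of this vector is nonzero, because $\omega$ is positive on the fibers of $\Pi^\circ\to Y$. By \eqref{eq:curv}, $[\eta^*,\xi]=0$. Lemma \ref{lem:pairs} now settles the cases $\sigma<2d$ and $(n,d)=(2,4),(4,3)$.

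In the remaining cases, either $n$ is even and $\sigma>2d$, or $n$ is odd and $\sigma\ge2d$. Suppose that some $\Sigma$ dominates $Y$.

\emph{Step 2: a flat endomorphism on a disc.}
On the open set where the closed form $\omega|_\Sigma$ has maximal rank, its kernel is a foliation with complex leaves. Choose a small disc in a leaf, through a point lying over a Hodge-generic point of $Y$. Its image $\gamma$ in $Y$ is not a point.

The flat connection is the sum of the Chern connection, the Higgs field and its adjoint. So \eqref{eq:curv} shows that the line $\C\xi$ is flat along the disc. Let $\fg=\bigoplus\fg^{k}$ be the Lie algebra $\mathfrak{so}_\rho$ or $\mathfrak{sp}_\rho$ of the polarization of $\V$, with its Hodge grading, where $\rho=\rk\V$. The component of $\xi$ in $\End\V$ is a nonzero element of $\fg^{-1}$. Its complex conjugate $\zeta\in\fg^{1}$ also spans a flat line. The periods of $\V$ along $\gamma$ therefore lie in the algebraic subset
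\[
\check{\mathcal D}_\zeta=\{\cF^\bullet:\zeta\cF^q\subset\cF^{q+1}\text{ for all }q\}
\]
of the compact dual $\check{\mathcal D}$ of the period domain.

At the base point, the tangent space of $\check{\mathcal D}$ is $\fg^{<0}$, and that of $\check{\mathcal D}_\zeta$ is contained in the kernel of $\ad\zeta$. By the Killing form, $\ad\zeta$ has the same rank on $\fg^{<0}$ as on $\fg^{\ge0}$. So the codimension of $\check{\mathcal D}_\zeta$ at this point is at least half the dimension of the nilpotent orbit of $\zeta$.

\emph{Step 3: this codimension is at least $\dim Y=\dim R_d$.}
Let $n$ be even. A nonzero nilpotent orbit in $\mathfrak{so}_\rho$ has dimension at least $2\rho-6$. The spaces $R_{\sigma/2}$ and $R_{\sigma/2\pm d}$ are Hodge pieces of $\V$, and $\sigma/2>d$. Hence $\rho\ge\dim R_d+2(n+2)$, which suffices.

Let $n$ be odd, and put $k=(\sigma-d)/2$. We claim that $\xi:R_k\to R_{k+d}$, a map between Hodge pieces of $\V$, has rank at least two. Otherwise the nonzero functional $\lambda(P)=\xi P\in R_\sigma$, on forms of degree $2k$, would satisfy $\lambda(P_1P_2)=\varphi(P_1)\varphi(P_2)$ for a functional $\varphi$ on forms of degree $k$. Then $\varphi$ satisfies the equations of the Veronese variety, so $\lambda$ is evaluation at a nonzero vector. But $\lambda$ kills $J_{2k}$, which has no base point since $2k\ge d$. This proves the claim.

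A nilpotent element of rank at least two in $\mathfrak{sp}_\rho$ has an orbit of dimension at least $2\rho-2$. So we need $\rho-1\ge\dim R_d$. If $\sigma\ge3d$, then $\rho\ge2\dim R_k\ge2\dim R_d$. The cases with $2d\le\sigma<3d$ are the following, and the inequality holds in each.
\[
\begin{array}{c|c|c}
(n,d)&\rho&\dim R_d\\\hline
(1,d),\ d\ge6&(d-1)(d-2)&\binom{d+2}2-9\\
(3,4)&60&45\\
(5,3)&42&35
\end{array}
\]

\emph{Step 4: conclusion.}
We use the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theorem 1.1]{BT} in the following form. If the periods along a positive-dimensional analytic germ in $Y$ lie in an algebraic subvariety of $\check{\mathcal D}$ of codimension at least $\dim Y$, then the germ lies in a proper weakly special subvariety. Thus the Zariski closure of $\gamma$ has a smaller algebraic monodromy group than $Y$.

On the other hand, this closure is Hodge-generic and has a nonconstant period map. Its algebraic monodromy group is therefore a nontrivial connected normal subgroup of the simple group $\mathrm{SO}_\rho$ or $\mathrm{Sp}_\rho$. This is a contradiction.
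\end{proof}

\subsection{Discriminants and proof of Theorem \ref{thm:hyp}}
The morphism $Y\to\overline U_{n,d}$ is given by forms of bounded degree on a finite open cover of $Y$. So \eqref{eq:degree} gives a constant $A_1$ such that
\begin{equation}\label{eq:disc}
\disc(f)\le A_1\,h(f,\E)
\end{equation}
for all $f$. The same holds for $\V$ in place of $\E$ if $(n,d)\ne(2,3)$. Choose $\delta>0$ with $\delta<\kappa$ and $\delta A_1\rk\E\le1$. Let $f$ be non-isotrivial with $b_T(f)\le\delta\disc(f)$.

\emph{Hodge-generic families.}
For cubic surfaces $Z$ is empty, so they are covered by the second case below. Otherwise the algebraic monodromy group of $f^*\V$ is nontrivial and normal in the simple group $\mathrm{SO}_\rho$ or $\mathrm{Sp}_\rho$, hence equal to it. Moreover
\[
c_T(f,\V)\le\rho\,b_T(f)\le h(f,\V).
\]
Theorem \ref{thm:main} applies with $\varepsilon=\frac12$.

\emph{Families not contained in $Z$.}
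By \eqref{eq:disc} and Proposition \ref{prop:arakelov}, we have $b_T(f)\le\frac12(2g+r+b_T(f))$. Thus $b_T(f)\le2g+r$, and Proposition \ref{prop:bounded} applies to $\E$. Since $\cU_{n,d}=[Y/\Gamma]$, the set $D_f\setminus T$ consists exactly of the bad places outside $T$. So $b_T$ is constant on each $P$. After a further stratification, $\disc$ and the property of being contained in $Z$ are also constant. Keep only those $P$ which contain one of our families.

Suppose that there is a nontrivial deformation $X\to\cU_{n,d}$ in such a $P$. Let $f$ be its member at a general $t\in B$, and let $\partial$ be a local generator of the tangent bundle of $B$ at $t$. Let $C'$ be a connected component of the $\Gamma$-cover attached to $f$, of degree $e$ over $C$. The derivative of the moduli map along $\partial$ is a nonzero rational section $\xi$ of $f'^*T_Y$. It defines a map $\nu:C'\to\Pi$, and $\xi$ is a rational section of $\nu^*\cL^{-1}$.

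Let $D^{\rm mov}$ be the union of the moving components of $D$. The field $\partial$ is a section of $T_{C\times B}(-\log D)\otimes\mathcal O(D^{\rm mov})$, and logarithmic vector fields lift to the $\Gamma$-cover. The Higgs field of $\E$ has logarithmic poles. So the poles of $\ad\xi$ are bounded by the pullback of $D^{\rm mov}$. The same is true of $\xi$, because $\ad$ identifies $[\E_\Q,\E_\Q]$ with a direct summand of $\End\E_\Q$. Together with Proposition \ref{prop:negative}, this gives
\[
\kappa\,e\disc(f)\le\deg\nu^*\cL\le e\,b_T(f)\le\delta\,e\disc(f).
\]
This is impossible, since $\disc(f)>0$ and $\delta<\kappa$. So every deformation in $P$ is trivial, and Corollary \ref{cor:count} completes the proof. \qed

\end{document}
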